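\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{assump}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ball}{\mathsf{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}

\title{Invariance implies the Gibbs property for inhomogeneous, non-smooth and long-range lattice diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

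\begin{document}
\maketitle

\begin{abstract}
We study the Langevin dynamics of real spins with convex pair interactions on an arbitrary graph of polynomial growth, and prove that every tempered stationary distribution is a Gibbs measure. Neither the distribution nor the dynamics is assumed to have any spatial symmetry. The potentials may vary from bond to bond, have kinks or linear pieces, grow at any polynomial rate, and have power-law range. This answers the question of Holley and Stroock for this class of diffusions in all dimensions. More generally, every tempered solution satisfies the Gibbs equations at each site up to an error that decays polynomially in time, which rules out periodic orbits. The proof shows that the probability current is transported by a random walk in the environment created by the spins, and derives a contraction estimate for a truncation of this current.
\end{abstract}

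\section{Introduction}

Let $S$ be the vertex set of an infinite connected graph. Let $\cE$ be a set of \emph{bonds}, consisting of all edges of the graph and, possibly, some further pairs of sites and some singletons. Each pair is given an orientation. For $\phi\in\R^S$ put $\nabla_e\phi=\phi(x)-\phi(y)$ if $e=(x,y)$, and $\nabla_e\phi=\phi(x)$ if $e=\{x\}$. Given convex functions $V_e:\R\to\R$ with $V_e(0)=0$, we consider
\begin{equation}\label{sde}
dX_t(x)=-\partial_xH(X_t)\,dt+\sqrt2\,dB_t(x),\qquad x\in S,
\end{equation}
where $H(\phi)=\sum_{e\in\cE}V_e(\nabla_e\phi)$ is a formal Hamiltonian and
\[
\partial_xH(\phi)=\sum_{e\ni x}V_e'(\nabla_e\phi)\,\nabla_e\one_x .
\]
At a kink, $V_e'$ denotes the mean of the two one-sided derivatives. A \emph{solution} is a process with continuous coordinates that satisfies \eqref{sde} and is adapted to a filtration in which the $B(x)$ are independent Brownian motions. With a single potential on the edges of $\Z^d$, this is the Ginzburg--Landau $\nabla\phi$ interface model \cite{FS,Fu}. Bond-dependent potentials describe interfaces in inhomogeneous or random media \cite{CK}, and singletons describe pinning or soft walls.

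The dynamics \eqref{sde} is designed to be reversible under the Gibbs measures of $H$. In this article we address the converse: must a stationary distribution be Gibbs? In infinite volume this is not automatic, because a probability current could be sustained forever by free energy arriving from infinity.

\subsection{Stationary and Gibbs measures: earlier work}

For stochastic Ising models, Holley \cite{Ho} proved that translation invariant stationary measures are Gibbs. Holley and Stroock \cite{HS1} removed translation invariance in dimensions one and two, and the case $d\ge3$ became a well-known problem; see \cite[Chapter IV]{Li}. The same two positive results were obtained for diffusions with compact spins in \cite{HS2}, and with unbounded spins by Fritz \cite{Fr}. See \cite{BRW} for extensions, and \cite{JK} for limit points and periodic orbits of finite-state systems in dimensions one and two. For the $\nabla\phi$ model, Funaki and Spohn \cite{FS} proved that shift invariant stationary measures with finite second moments are Gibbs when the potential is uniformly convex. Non-convex potentials, again with shift invariance, are treated in \cite{DNV}.

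The main tool in this literature compares the entropy produced in a box with the entropy flowing across its boundary. Without translation invariance, the comparison is conclusive when $\sum_r r^{1-d}=\infty$, that is, when $d\le2$. In higher dimensions one can instead try to prove uniqueness of the stationary measure from a logarithmic Sobolev inequality \cite{Ze}, but massless models have many Gibbs measures and no spectral gap. The restriction on the dimension reflects a real phenomenon: deterministic extended gradient flows can have periodic orbits when $d\ge3$ \cite{GS}. We know of no published result for nonlinear massless models in $d\ge3$ that dispenses with spatial homogeneity.

\subsection{The Gibbs property without symmetry or ellipticity}

Theorem \ref{thm:gibbs} shows that tempered stationary distributions of \eqref{sde} are Gibbs on every graph of polynomial growth. Theorem \ref{thm:rate} is a quantitative version for non-stationary solutions, with an exponent that does not depend on the dimension for finite-range interactions. There are no translations to average over in this setting. Parabolic regularity theory is also unavailable, since $V_e''$ is only a non-negative measure.

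We work with the local current $v_t(x)=\partial_xH+\partial_x\log\rho_t$, where $\rho_t$ is the density of a large finite system. Two facts about it are played against each other. First, along the trajectory of the system, $v$ is transported by a random walk with the symmetric, time-dependent jump rates $V_e''(\nabla_eX_t)$. Hence $u=(|v|-k)_+$ is a subsolution for every level $k>0$. Second, the time integral of $v(x)$ is minus the displacement of the spin at $x$, up to Brownian terms. Spins move sub-ballistically, so $u(x)$ must return to zero in every long time window. For $u(x)$ to grow back, mass has to flow in from other sites, and this dissipates energy whatever the jump rates are. The resulting Poincar\'e inequality in the time variable takes the place of ellipticity. The truncation makes the errors smaller than any power of time, so they can be summed over any polynomial volume. This is what removes the restriction on the dimension.

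Several ingredients come from earlier work. The random walk is the one in the Helffer--Sj\"ostrand representation \cite{HSj,DGI}. Weighted distances between synchronously coupled processes, and a random walk representation of the derivative in the initial condition, were used in \cite{BB} to obtain local convergence rates for reflected Brownian motions that are uniform in the system size. The study of Fisher information along time-reversed trajectories is due to Fontbona and Jourdain \cite{FJ}. Truncated energies go back to De Giorgi \cite{DG}. The principle that a bounded orbit of an averaged non-expansive map must slow down is due to Ishikawa \cite{Is}.

\subsection{What is not covered}

We do not treat non-convex potentials, or potentials that take the value $+\infty$. Our notion of temperedness involves moments of all orders, which is more than \cite{FS} needs in the shift invariant case. We do not know the optimal exponent in Theorem \ref{thm:rate}.

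\subsection{General notation}

Fix a root $o\in S$. Write $\dist$ for the graph distance, $|x|=\dist(o,x)$, and $\ball(x,r)$ for a closed ball. The length $|e|$ of a pair is the distance between its sites, and singletons have length $1$. Put $\langle e\rangle=1+\max_{x\in e}|x|$. We use $|\cdot|_p$ for the $\ell^p$ norm of a vector and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. The Euclidean gradient is $D$. Constants $C$ may change from line to line.

The state space $\Omega$ is $\R^S$ if $\cE$ contains a singleton. Otherwise $H$ depends only on height differences, and $\Omega$ is $\R^S$ modulo constants. We write $\mu_t$ for the law of $X_t$ on $\Omega$. A probability measure $\mu$ on $\Omega$ is \emph{stationary} if some solution has $\mu_t=\mu$ for all $t\ge0$. Finally, $\cC$ is the class of functions on $\Omega$ that depend on finitely many coordinates and are $C^2$ and bounded together with their first two derivatives.

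\section{The Gibbs property of stationary and limiting distributions}

\subsection{Parameters and assumptions}

\begin{assump}\label{as}
There are constants $C_0,d,m\ge1$ and $s\in(0,1)$ such that:
\begin{itemize}
\item[I.] $|\ball(x,r)|\le C_0r^d$ for all $x\in S$ and $r\ge1$;
\item[II.] each $V_e:\R\to\R$ is convex;
\item[III.] $|V_e'(r)|\le\kappa_e|e|^{-d-s}(1+|r|)^m$ for all $e$ and $r$, where $\sup_e\langle e\rangle^{-\epsilon}\kappa_e<\infty$ for every $\epsilon>0$.
\end{itemize}
\end{assump}

Condition I is only an upper bound on volumes. No isoperimetric or Poincar\'e inequality is required. Condition II makes the jump rates of the random walk non-negative. The factors $\kappa_e$ in III allow for unbounded disorder. If the bonds have bounded length, then III does not depend on $s$, and $s$ may be taken arbitrarily close to $1$.

\begin{definition}[Temperedness]\label{def:temp}
A probability measure $\mu$ on $\Omega$ is \emph{tempered} if
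\[
\sup_{e\in\cE}\ \langle e\rangle^{-\epsilon}\int|\nabla_e\phi|^q\,\mu(d\phi)<\infty\qquad\text{for all }q\ge1,\ \epsilon>0.
\]
A solution is \emph{tempered} if these bounds hold for $\mu_t$ uniformly in $t\ge0$.
\end{definition}

For the nearest-neighbor $\nabla\phi$ model this restricts only the gradients, so tilted surfaces are allowed. Neither Assumption \ref{as} nor Definition \ref{def:temp} depends on the choice of root.

\subsection{A functional measuring the failure of the Gibbs property}

Let $\mu$ be tempered and $\Lambda\subset S$ finite. By I and III, for $\mu$-almost every configuration outside $\Lambda$, the series $H_\Lambda=\sum_{e\cap\Lambda\neq\emptyset}V_e(\nabla_e\phi)$ defines a finite convex function of $\phi|_\Lambda$. We call $\mu$ a \emph{Gibbs measure} if, for every such $\Lambda$, the conditional law of $\phi|_\Lambda$ given $\phi|_{\Lambda^c}$ has a density proportional to $e^{-H_\Lambda}$. If $\Omega$ is the quotient space, we first set the height to zero at a site outside $\Lambda$. Define
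\begin{equation}\label{defect}
\cJ_x(\mu,F)=\int\big(F\,\partial_xH-\partial_xF\big)\,d\mu,\qquad x\in S,\ F\in\cC.
\end{equation}
If all these quantities vanish, then $\mu$ is Gibbs. This standard fact is proved in Lemma \ref{lem:dlr}.

\subsection{Main results}

\begin{theorem}\label{thm:gibbs}
Under Assumption \ref{as}, every tempered stationary distribution of \eqref{sde} is a Gibbs measure.
\end{theorem}

This is a consequence of the following estimate, which involves no averaging in space or time.

\begin{theorem}\label{thm:rate}
Let Assumption \ref{as} hold, let $X$ be a tempered solution, and let $0<\beta<\frac{s}{2(1+s)}$. For every $x\in S$ and $F\in\cC$ there is a constant $C$ such that
\[
|\cJ_x(\mu_t,F)|\le Ct^{-\beta},\qquad t\ge1.
\]
If the bonds have bounded length, this holds for every $\beta<1/4$.
\end{theorem}

\begin{cor}[Limit points and periodic orbits]\label{cor}
Let Assumption \ref{as} hold and let $X$ be a tempered solution. Then $(\mu_t)_{t\ge0}$ is tight, and all its weak limit points as $t\to\infty$ are Gibbs measures. If $t\mapsto\mu_t$ is periodic, then it is constant.
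\end{cor}

\begin{remark}\label{rem:sharp}
Some hypotheses of this kind are needed even in the Gaussian case. Let $\cE$ be the edge set of a transient graph and $V_e(r)=r^2/2$, so that $\partial_xH(\phi)=-\Delta_S\phi(x)$ for the graph Laplacian $\Delta_S$. Let $G_t$ be the stationary solution whose marginals are the Gaussian free field.
\begin{itemize}
\item[(i)] \emph{Temperedness cannot be dropped.} On $\Z^d$, $d\ge3$, choose $z\in\mathbb{C}$ with $z+z^{-1}=2+i$, and let $\theta$ be an independent uniform angle. Then $G_t(x)+\operatorname{Re}(e^{i(t+\theta)}z^{x_1})$ is a stationary solution. Its law gives $\Delta_S\phi(0)$ the second moment $2d+\frac12$, whereas a Gibbs measure gives $2d$.
\item[(ii)] \emph{Condition I cannot be replaced by bounded degree.} On the $3$-regular tree, let $f$ increase by one along two of the edges at each site and decrease by one along the third. Then $\Delta_Sf=1$, so $G_t+f+t$ is a solution. Its law on $\Omega$ is stationary and tempered, but $\cJ_x(\mu,1)=-1$, so it is not Gibbs.
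\item[(iii)] \emph{The decay can be polynomial.} On $\Z^d$, $d\ge3$, let $f(x)=|x_1|$. The tempered solution $G_t+e^{t\Delta_S}f$ has $|\cJ_0(\mu_t,1)|$ of order $t^{-1/2}$.
\end{itemize}
\end{remark}

\subsection{Applications of Theorem \ref{thm:gibbs}}

Assumption \ref{as} holds in each of the following examples.

\begin{example}[Solid-on-solid and anharmonic surfaces]
Take $V_e(r)=|r|^p$, with any $1\le p<\infty$, on the edges of $\Z^d$ or of a Cayley graph of polynomial growth. The case $p=1$ is the real-valued solid-on-solid model, whose drift is discontinuous and whose Hessian vanishes almost everywhere.
\end{example}

\begin{example}[Random media]
Let $S$ be any infinite connected subgraph of $\Z^d$, such as a supercritical percolation cluster. Put identically distributed random convex potentials on its edges, with $|V_e'(r)|\le\kappa_e(1+|r|)^m$ and all moments of $\kappa_e$ finite. By the Borel--Cantelli lemma, III holds almost surely. The theorems then apply to each realization of the medium separately. No covariance of the stationary measure under shifts of the medium is needed.
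\end{example}

\begin{example}[Long-range interactions]
On $\Z^d$, $d\ge1$, let every pair be a bond, with $V_e=|e|^{-d-\sigma}V$ for some $\sigma>0$ and some convex $V$ of polynomial growth. Any $s<\min(\sigma,1)$ is admissible. Thus every summable power law is covered. In this example temperedness concerns all height differences, since all pairs are bonds.
\end{example}

\section{Proofs: The current in a finite system}\label{sec:finite}

In this section $\Lambda$ is a finite set and $H=\sum_{e\subset\Lambda}V_e(\nabla_e\phi)$. The $V_e$ are smooth and convex, and their first two derivatives grow at most polynomially. Let $Y$ solve
\[
dY_t=-DH(Y_t)\,dt+\sqrt2\,dB_t,\qquad 0\le t\le T,
\]
in $\R^\Lambda$, starting from a non-degenerate Gaussian law. By convexity there is no explosion, and $\sup_{t\le T}|Y_t|_2$ has all moments. The density $\rho_t$ of $Y_t$ is positive, and it is jointly smooth in time and space for $t>0$. Define
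\[
w_t=DH+D\log\rho_t,\qquad v_t=w_t(Y_t),\qquad v_*=\sup_{0<t\le T}|v_t|_\infty .
\]
Put $a_t(x,y)=a_t(y,x)=V_e''(\nabla_eY_t)$ if $e=(x,y)$ is a bond, and $c_t(x)=V_e''(Y_t(x))$ if $e=\{x\}$ is a bond. These quantities are zero otherwise. Then
\[
D^2H(Y_t)=-Q_t+c_t,\qquad\text{where}\quad Q_tf(x)=\sum_ya_t(x,y)\big(f(y)-f(x)\big).
\]

\subsection{The random walk and time reversal}

We start with a maximum principle for the current.

\begin{lemma}[A priori bound]\label{lem:apriori}
For $q\ge2$ we have $\|v_*\|_q\le2\,\big\||v_0|_\infty\big\|_q$.
\end{lemma}

\begin{proof}
The derivative $\Pi_t$ of the flow in its initial condition solves $\dot\Pi_t=(Q_t-c_t)\Pi_t$, with $\Pi_0=I$. Since $Q_t$ is symmetric, $\Pi_t(y,x)$ is the probability that a walk started at $x$, with jump rates $a$ and killing rate $c$, is at $y$ at time $t$. The semigroup $P_t$ of $Y$ therefore satisfies
\begin{equation}\label{commute}
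|DP_tf|_\infty\le P_t|Df|_\infty
\end{equation}
for $f\in C_c^\infty$. This semigroup is symmetric with respect to $\pi=e^{-H}d\phi$ and is a contraction on $L^1(\pi)$. By a cutoff argument, \eqref{commute} extends, almost everywhere, to all smooth $f$ with $f,|Df|_\infty\in L^1(\pi)$.

Take $f=\rho_0e^H$. Then $P_tf=\rho_te^H$ and $Df=fw_0$. Dividing \eqref{commute} by $P_tf$ and using symmetry and the Markov property, we obtain
\[
|v_t|_\infty\le\E\big[|v_0|_\infty\,\big|\,Y_t\big]=\E\big[|v_0|_\infty\,\big|\,Y_r,\ r\ge t\big].
\]
The claim follows from Doob's inequality and the continuity of $t\mapsto v_t$.
\end{proof}

In particular $D\rho_t$ is integrable. Integration by parts then gives, for bounded $C^1$ functions $F$ with bounded gradient,
\begin{equation}\label{ibp}
\E\big[(F\,\partial_xH-\partial_xF)(Y_t)\big]=\E\big[F(Y_t)\,v_t(x)\big].
\end{equation}

We use F\"ollmer's time reversal theorem \cite{Fo} (see also \cite{CCGL}) in the following form. Suppose that $dY=b(Y)dt+\sqrt2\,dB$, where $b$ is smooth and $\E\int_0^T|b(Y_t)|_2^2dt<\infty$. Then $\hat Y_r=Y_{T-r}$, $0\le r<T$, solves
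\[
d\hat Y_r=(-b+2D\log\rho_{T-r})(\hat Y_r)\,dr+\sqrt2\,d\hat B_r
\]
for a Brownian motion $\hat B$ in the filtration of $\hat Y$. In our case the reversed drift is $2w_{T-r}-DH$. Below, $\hat v_r=v_{T-r}$, and $\hat Q$, $\hat c$ are defined in the same way.

\begin{lemma}[Backward dynamics of the current]\label{lem:back}
\leavevmode
\begin{itemize}
\item[(i)] The process $\hat v_r+\int_0^r(\hat Q_{r'}-\hat c_{r'})\hat v_{r'}\,dr'$, $0\le r\le T/2$, is a continuous martingale in the filtration of $\hat Y$, with all moments finite.
\item[(ii)] For $T/2\le t'\le t\le T$,
\[
\int_{t'}^tv_r\,dr=Y_{t'}-Y_t+\frac{(B_t-B_{t'})-(\hat B_{T-t'}-\hat B_{T-t})}{\sqrt2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The Fokker--Planck equation is $\partial_t\rho=\operatorname{div}(\rho w)$, or equivalently $\partial_t\log\rho=\operatorname{div}w+|w|_2^2-w\cdot DH$. Differentiating and using that $w$ is a gradient, we get
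\[
\partial_tw=\Delta w+\big((2w-DH)\cdot D\big)w-(D^2H)w .
\]
By It\^o's formula, $w_{T-r}(\hat Y_r)$ has drift $D^2H(\hat Y_r)\hat v_r$. So the process in (i) is a local martingale. Its supremum has all moments by Lemma \ref{lem:apriori}, which proves (i). For (ii), add the two identities
\begin{align*}
Y_{t'}-Y_t&=\int_{t'}^tDH(Y_r)\,dr-\sqrt2\,(B_t-B_{t'}),\\
Y_{t'}-Y_t&=\int_{t'}^t\big(2v_r-DH(Y_r)\big)dr+\sqrt2\,(\hat B_{T-t'}-\hat B_{T-t}).\qedhere
\end{align*}
\end{proof}

\subsection{Contraction of the truncated current}

The next estimate is the core of the argument. Its constants are absolute, and the potentials enter only through time integrals of the jump rates.

Fix weights $\omega:\Lambda\to(0,\infty)$, numbers $k>0$ and $K\ge1$, and an integer $j\ge1$. Divide $[T/2,T]$ into $j$ \emph{windows} of length $\tau=T/(2j)$. Set
\[
\alpha_t(x)=\sum_ya_t(x,y)\Big(1+256K^2\,\frac{|\omega_x-\omega_y|}{\omega_x}\Big),\qquad Z_x=v_*^2\Big(1+\int_{T/2}^T\alpha_t(x)\,dt\Big).
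\]
Let $\cB_x$ be the event that, for at least one window $I$,
\begin{equation}\label{bad}
\int_I\alpha_t(x)\,dt\ge K\qquad\text{or}\qquad\Big|\int_Iv_t(x)\,dt\Big|>k\tau .
\end{equation}

\begin{prop}[Truncated contraction]\label{prop}
We have
\[
\sum_x\omega_x\,\E\big(|v_T(x)|-k\big)_+^2\le\sum_x\omega_x\,\E\Big[Z_x\big(e^{-j/(16K)}+4\cdot\one_{\cB_x}\big)\Big].
\]
\end{prop}

\begin{proof}
Put $u_t(x)=(|v_t(x)|-k)_+$ and
\[
\Gamma_t(x)=\sum_ya_t(x,y)\big(u_t(y)-u_t(x)\big)^2,\qquad U(t)=\sum_x\omega_x\E u_t(x)^2,\qquad \eta=\sum_x\omega_x\E[Z_x\one_{\cB_x}].
\]
Fix a window $I=[t-\tau,t]$ and let $\cD=\sum_x\omega_x\E\int_I\Gamma_r(x)\,dr$.

\emph{Step 1: $u$ is a subsolution.} Let $\theta$ be the left derivative of $z\mapsto(|z|-k)_+$ at $z=v(x)$. We claim that
\begin{equation}\label{kato}
\theta\cdot\big((Q-c)v\big)(x)\le Qu(x).
\end{equation}
Indeed, $\theta\,(v(y)-v(x))\le u(y)-u(x)$ by convexity, and $\theta\,v(x)\ge0$. By Lemma \ref{lem:back}(i), the It\^o--Tanaka formula and \eqref{kato},
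\[
M_r=u_{t-r}(x)+\int_{t-r}^t|Q_{r'}u_{r'}(x)|\,dr',\qquad0\le r\le\tau,
\]
is a non-negative continuous submartingale in the backward filtration. The same argument applied to the convex function $(|z|-k)_+^2$, whose derivative at $v(x)$ is $2u(x)\theta$, gives
\begin{equation}\label{energy0}
\E u_t(x)^2\le\E u_{t-\tau}(x)^2+2\,\E\int_Iu_r(x)\,Q_ru_r(x)\,dr.
\end{equation}

\emph{Step 2: a Poincar\'e inequality in time.} Define the backward stopping times
\[
\sigma_1=\tau\wedge\inf\Big\{r\ge0:\int_{t-r}^t\alpha_{r'}(x)\,dr'\ge K\Big\},\qquad\sigma_2=\sigma_1\wedge\inf\{r\ge0:u_{t-r}(x)=0\}.
\]
We have $|Qu(x)|^2\le\alpha(x)\Gamma(x)$. The Cauchy--Schwarz inequality in time therefore gives
\begin{equation}\label{Mbound}
M_{\sigma_i}^2\le2u_{t-\sigma_i}(x)^2+2K\int_I\Gamma_r(x)\,dr,\qquad i=1,2.
\end{equation}
Outside $\cB_x$ we have $\sigma_1=\tau$. Moreover, the continuous function $v(x)$ attains its mean value on $I$, which then lies in $[-k,k]$. Hence $u_{t-\sigma_2}(x)=0$ outside $\cB_x$. On $\cB_x$ we use $u(x)^2\le Z_x$. Optional stopping gives $\E M_0^2\le\E M_{\sigma_2}^2$, so summing \eqref{Mbound} against $\omega$ yields
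\begin{equation}\label{poincare}
U(t)\le2\eta+2K\cD.
\end{equation}
Similarly, Doob's inequality up to time $\sigma_1$ and \eqref{Mbound} yield
\begin{equation}\label{doob}
\sum_x\omega_x\,\E\sup_{r\le\sigma_1}u_{t-r}(x)^2\le8\big(U(t-\tau)+\eta+K\cD\big),
\end{equation}
where $\sigma_1$ is the stopping time associated with $x$.

\emph{Step 3: the weighted energy inequality.} Write $u_x=u_r(x)$ and $\bar\omega=(\omega_x+\omega_y)/2$. By Young's inequality,
\begin{align*}
2(u_x-u_y)(\omega_xu_x-\omega_yu_y)&=2\bar\omega(u_x-u_y)^2+(\omega_x-\omega_y)(u_x-u_y)(u_x+u_y)\\
&\ge\bar\omega(u_x-u_y)^2-\frac{(\omega_x-\omega_y)^2}{4\bar\omega}(u_x+u_y)^2\\
&\ge\bar\omega(u_x-u_y)^2-|\omega_x-\omega_y|(u_x^2+u_y^2).
\end{align*}
Multiply by $a_r(x,y)$ and sum over unordered pairs. By the symmetry of $a_r$,
\[
2\sum_x\omega_xu_r(x)Q_ru_r(x)\le-\frac12\sum_x\omega_x\Gamma_r(x)+\frac1{256K^2}\sum_x\omega_x\alpha_r(x)u_r(x)^2 .
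\]
Also,
\[
\int_I\alpha_r(x)u_r(x)^2dr\le K\sup_{r\le\sigma_1}u_{t-r}(x)^2+Z_x\one_{\cB_x}.
\]
Put $\gamma=1/(32K)$. Combining these two bounds with \eqref{energy0} and \eqref{doob}, we get
\[
U(t)+\tfrac12\cD\le U(t-\tau)+\gamma\big(U(t-\tau)+\eta+K\cD\big)+\gamma\eta ,
\]
and hence
\begin{equation}\label{energy}
U(t)+\tfrac14\cD\le(1+\gamma)U(t-\tau)+2\gamma\eta .
\end{equation}

\emph{Step 4: iteration.} By \eqref{poincare}, $\cD/4\ge4\gamma(U(t)-2\eta)$. So \eqref{energy} gives $(1+4\gamma)U(t)\le(1+\gamma)U(t-\tau)+10\gamma\eta$, and therefore
\[
U(t)-4\eta\le\frac{1+\gamma}{1+4\gamma}\big(U(t-\tau)-4\eta\big).
\]
The ratio is at most $1-2\gamma\le e^{-1/(16K)}$. Iterating over the $j$ windows gives $U(T)\le e^{-j/(16K)}U(T/2)+4\eta$. Finally, $U(T/2)\le\sum_x\omega_x\E Z_x$.
\end{proof}

\section{Proofs: The infinite system}

Throughout this section Assumption \ref{as} holds and $X$ is a tempered solution. Since the root is arbitrary, it suffices to prove Theorem \ref{thm:rate} for $x=o$ and large $t=T$. Put
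\begin{equation}\label{scales}
J_e=|e|^{-d-s},\qquad n=T^{(2m+7+d/s)/s},\qquad\Lambda=\ball(o,n).
\end{equation}

For random variables $\Xi$ and deterministic $\Psi>0$, write $\Xi\prec\Psi$ if for all $q\ge1$ and $\epsilon>0$ we have $\|\Xi\|_q\le C_{q,\epsilon}T^\epsilon\Psi$ for all large $T$. The bound is required to be uniform over the sites, bonds and times under consideration. By the inequalities of H\"older and Minkowski, such bounds can be multiplied, summed and integrated. They also pass to maxima over polynomially many terms. If $\Xi\prec\Psi$ and $\delta>0$, then $\mathbb{P}(|\Xi|\ge T^\delta\Psi)$ decays faster than any power of $T$. For example, $\kappa_e\prec1$ and $\nabla_eX_t\prec1$ for $e\subset\Lambda$.

\subsection{Volume estimates and displacement of the spins}

\begin{lemma}[Summation estimates]\label{lem:sum}
\leavevmode
\begin{itemize}
\item[(i)] For $x\in S$, $\ell\ge1$ and $0\le\epsilon<s$, we have $\sum_{e\ni x}J_e|e|^\epsilon\min(1,|e|/\ell)\le C_\epsilon\ell^{\epsilon-s}$. This remains true if the sum includes all pairs containing $x$.
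\item[(ii)] For $x\in\Lambda$, $1\le\ell\le n$ and $t\ge0$, we have $\sum_{e\ni x}\min(1,|e|/\ell)\,|V_e'(\nabla_eX_t)|\prec\ell^{-s}$.
\item[(iii)] Let $L\ge2$ and $\omega_x=(1+|x|/L)^{-d-s}$. Then, for $r\ge1$ and $x\in S$,
\[
\sum_y\omega_y\le CL^d,\qquad\sum_{|y|>r}\omega_y\le CL^{d+s}r^{-s},\qquad\sum_{y\ne x}\frac{|\omega_x-\omega_y|}{\dist(x,y)^{d+s}}\le CL^{-s}\omega_x .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By I, at most $C2^{id}$ pairs containing $x$ have length in $[2^i,2^{i+1})$. Summing over $i$ gives (i) and the first two bounds in (iii). By III and temperedness, $\|V_e'(\nabla_eX_t)\|_q\le C_{q,\epsilon}J_e(n|e|)^\epsilon$ when $e$ meets $\Lambda$. So (ii) follows from (i).

For the last bound in (iii), let $\ell=(L+|x|)/2$. Then
\[
|\omega_x-\omega_y|\le C\omega_x\min\big(1,\dist(x,y)/\ell\big)+\omega_y\one_{\{\dist(x,y)>\ell\}}.
\]
The sum is thus at most $C\omega_x\ell^{-s}+CL^d\ell^{-d-s}\le CL^{-s}\omega_x$.
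\end{proof}

The next lemma will control the second event in \eqref{bad}. It rests on the cancellation of pair forces in a spatial average.

\begin{lemma}[Sub-ballistic motion]\label{lem:disp}
For $|x|\le n/2$, $1\le\tau\le T$ and $t\ge0$,
\[
X_{t+\tau}(x)-X_t(x)\prec\tau^{1/(1+s)}.
\]
\end{lemma}

\begin{proof}
Let $\ell=\tau^{1/(1+s)}$. For large $T$ we have $\ball(x,\ell)\subset\Lambda$. All edges are bonds, so summing along a shortest path gives $X_t(y)-X_t(x)\prec\ell$ for $y\in\ball(x,\ell)$ and all $t$. If this ball contains a singleton bond, then $X_t(x)\prec\ell$ for all $t$, and we are done.

Otherwise let $\psi_y=(1-\dist(x,y)/\ell)_+$, fix $p\ge2$, and set
\[
\Sigma=\sum_y\psi_y^p\ge1,\qquad\bar X_t=\Sigma^{-1}\sum_y\psi_y^pX_t(y).
\]
Then $\bar X_t-X_t(x)\prec\ell$. The martingale part of $\bar X$ is a Brownian motion with variance at most $2$ per unit time. The drift of $\bar X$ is $-\Sigma^{-1}\sum_eV_e'(\nabla_eX_t)\nabla_e(\psi^p)$, and only pairs contribute to it. Its absolute value is at most
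\[
p\,\Sigma^{-1}\sum_y\psi_y^{p-1}\sum_{e\ni y}\min(1,|e|/\ell)\,|V_e'(\nabla_eX_t)|\prec\ell^{d/p-s}.
\]
Here we used Lemma \ref{lem:sum}(ii) and H\"older's inequality, which gives $\sum_y\psi_y^{p-1}\le|\ball(x,\ell)|^{1/p}\Sigma$. Thus
\[
X_{t+\tau}(x)-X_t(x)\prec\ell+\sqrt\tau+\tau\ell^{d/p-s}\le3\ell\,T^{d/p}.
\]
Since $p$ is arbitrary, the lemma follows.
\end{proof}

\subsection{A synchronously coupled finite system}

For $e\subset\Lambda$, let $\tilde V_e$ be the convolution of $V_e$ with a smooth even probability density supported in $[-h,h]$, where $h\le1/T$. These potentials are convex and satisfy III up to a constant factor. Their second derivatives grow at most polynomially, and $\tilde V_e'\to V_e'$ pointwise as $h\to0$. By dominated convergence we can choose $h$ so small that
\begin{equation}\label{moll}
\sum_{e\subset\Lambda}\int_0^T\big|(\tilde V_e'-V_e')(\nabla_eX_t)\big|\,dt
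\end{equation}
has $L^q$ norm at most $1/T$ for $q=T$. In particular, \eqref{moll} is $\prec1/T$.

Let $\tilde H=\sum_{e\subset\Lambda}\tilde V_e(\nabla_e\phi)$, and let $\xi$ be a standard Gaussian vector in $\R^\Lambda$, independent of $(X,B)$. Using the same Brownian motions as in \eqref{sde}, define $Y$ by
\[
dY_t=-D\tilde H(Y_t)\,dt+\sqrt2\,dB_t,\qquad Y_0=X_0|_\Lambda+\xi/T.
\]
Conditionally on $X_0$, this is a system of the kind studied in Section \ref{sec:finite}. We use the notation of that section for it, with $\rho_t$ the conditional density. All the results there can be averaged over $X_0$. Since $v_0=D\tilde H(Y_0)-T\xi$, Lemma \ref{lem:apriori} gives
\begin{equation}\label{vstar}
v_*\prec T.
\end{equation}

The following comparison uses only the monotonicity of the forces, and not their continuity.

\begin{lemma}[Coupling error]\label{lem:couple}
Let $W=Y-X|_\Lambda$. Then $\sup_{t\le T}|W_t|_\infty\prec T$, and $\sup_{t\le T}|W_t(x)|\prec1/T$ for $|x|\le n/2$.
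\end{lemma}

\begin{proof}
The Brownian terms cancel, so $W$ is absolutely continuous and
\[
\dot W(x)=-\sum_{e\subset\Lambda}\Phi_e\,\nabla_e\one_x+g(x)+\tilde g(x),\qquad\Phi_e=\tilde V_e'(\nabla_eY)-\tilde V_e'(\nabla_eX).
\]
Here $g(x)=\sum_{e\ni x,\,e\not\subset\Lambda}V_e'(\nabla_eX)\nabla_e\one_x$, and $\tilde g$ is the mollification error. By \eqref{moll}, $\int_0^T|\tilde g|_1dt\prec1/T$. Convexity gives $\Phi_e\nabla_eW\ge0$, with $\Phi_e=0$ when $\nabla_eW=0$. At a site where $|W|$ is maximal, the terms $\Phi_e$ therefore cannot increase $|W|$. Hence $\frac{d}{dt}|W|_\infty\le|g|_\infty+|\tilde g|_\infty$ for almost every $t$. Since $|g|_\infty\prec1$ by Lemma \ref{lem:sum}(ii), the first claim follows. It implies $\Phi_e\prec J_eT^m$.

Now let $\psi_x=(1-|x|/n)_+$ and let $p$ be an even integer. Then
\[
\frac1p\frac{d}{dt}|\psi W|_p^p=-\sum_{e\subset\Lambda}\Phi_e\nabla_e(\psi^pW^{p-1})+\sum_x\psi_x^pW(x)^{p-1}\big(g(x)+\tilde g(x)\big).
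\]
Singletons contribute non-positive terms. For a pair $e$, label its sites $x,y$ so that $\psi_x\ge\psi_y$. Then
\[
\nabla_e(\psi^pW^{p-1})=\psi_y^p\,\nabla_e(W^{p-1})+W(x)^{p-1}\nabla_e(\psi^p).
\]
The product of the first term with $\Phi_e$ is non-negative. The second term is at most $p|\nabla_e\psi|\,|\psi_xW(x)|^{p-1}$ in absolute value. By H\"older's inequality, $\frac{d}{dt}|\psi W|_p\le|b|_p+|\tilde g|_p$, where
\[
b(x)=p\sum_{e\ni x,\,e\subset\Lambda}\min(1,|e|/n)\,|\Phi_e|+\psi_x|g(x)|.
\]
If $e\ni x$ is not contained in $\Lambda$, then $\psi_x\le\min(1,|e|/n)$. So Lemma \ref{lem:sum}(i)--(ii) gives $b(x)\prec T^mn^{-s}$. Consequently
\[
\sup_{t\le T}|\psi W_t|_p\prec n^{d/p}\big(T^{-1}+T^{m+1}n^{-s}\big)\le2n^{d/p}T^{-1}.
\]
Since $p$ is arbitrary and $\psi\ge1/2$ on $\ball(o,n/2)$, the second claim follows.
\end{proof}

Lemma \ref{lem:couple} gives, for $t\le T$,
\begin{equation}\label{Ybounds}
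\begin{aligned}
\nabla_eY_t&\prec T\quad(e\subset\Lambda),&\qquad\partial_x\tilde H(Y_t)&\prec T^m\quad(x\in\Lambda),\\
\nabla_eY_t&\prec1\quad(e\subset\ball(o,n/2)),&\qquad\partial_x\tilde H(Y_t)&\prec1\quad(|x|\le n/3).
\end{aligned}
\end{equation}
For the last bound, note that a bond at $x$ that leaves $\ball(o,n/2)$ has length at least $n/6$. The total force along such bonds is thus $\prec T^mn^{-s}\le1$.

The jump rates $a_t(x,y)$ may be very large when $h$ is small. Their time integrals, however, are bounded uniformly in $h$.

\begin{lemma}[Integrated jump rates]\label{lem:rates}
Let $e=(x,y)\subset\Lambda$, and let $I\subset[0,T]$ be an interval of length $|I|\ge1$. Then $\int_Ia_t(x,y)\,dt\prec J_eT^{2m+1}$. If $e\subset\ball(o,n/3)$, then $\int_Ia_t(x,y)\,dt\prec J_e|I|$.
\end{lemma}

\begin{proof}
The process $\zeta=\nabla_eY$ has quadratic variation $4t$ and drift $\partial_y\tilde H(Y)-\partial_x\tilde H(Y)$. For $I=[t',t]$, It\^o's formula gives
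\[
2\int_Ia_r(x,y)\,dr=\tilde V_e(\zeta_t)-\tilde V_e(\zeta_{t'})-\int_I\tilde V_e'(\zeta_r)\,d\zeta_r .
\]
By III, \eqref{Ybounds} and the Burkholder--Davis--Gundy inequality, the right side is $\prec J_e(T^{m+1}+T^{2m}|I|+T^m|I|^{1/2})$. If $e\subset\ball(o,n/3)$, it is $\prec J_e(1+|I|+|I|^{1/2})$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Fix $\delta\in(0,1/4)$. We apply Proposition \ref{prop} to $Y$, with the weights $\omega$ of Lemma \ref{lem:sum}(iii) and with
\[
L=T^{1/s},\qquad K=T^{1/2},\qquad j=\lceil T^{1/2+\delta}\rceil,\qquad\tau=\frac{T}{2j},\qquad k=T^\delta\tau^{-s/(1+s)} .
\]
Note that $\tau$ is of order $T^{1/2-\delta}$ and that $K^2=L^s=T$.

\emph{Step 1: the events $\cB_x$.} By Lemma \ref{lem:sum}(i) and (iii),
\[
\sum_{y\ne x}\dist(x,y)^{-d-s}\Big(1+256K^2\frac{|\omega_x-\omega_y|}{\omega_x}\Big)\le C .
\]
Together with Lemma \ref{lem:rates} and \eqref{vstar}, this gives $Z_x\prec T^{2m+3}$ for all $x\in\Lambda$.

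Let $|x|\le n/4$ and let $I$ be a window. The sites $y\in\ball(o,n/3)$ contribute $\prec\tau$ to $\int_I\alpha_t(x)dt$. Every other site $y$ has $\omega_y\le\omega_x$ and $\dist(x,y)\ge n/12$. These sites therefore contribute $\prec K^2T^{2m+1}n^{-s}\le1$ in total. Hence
\[
\int_I\alpha_t(x)\,dt\prec\tau\le T^{-\delta}K .
\]
By Lemmas \ref{lem:back}(ii), \ref{lem:disp} and \ref{lem:couple}, we also have
\[
\int_Iv_t(x)\,dt\prec\tau^{1/(1+s)}=T^{-\delta}k\tau .
\]
So $\mathbb{P}(\cB_x)$ decays faster than any power of $T$, uniformly in $|x|\le n/4$.

\emph{Step 2: the current at the root.} The factor $e^{-j/(16K)}\le e^{-T^\delta/16}$ also decays faster than any power, while $\sum_x\omega_x\le CT^{d/s}$. For the sites not covered by Step 1, Lemma \ref{lem:sum}(iii) and \eqref{scales} give
\[
\sum_{x\in\Lambda,\,|x|>n/4}\omega_xZ_x\prec T^{2m+3}L^{d+s}n^{-s}=T^{-3}.
\]
Since $\omega_o=1$, Proposition \ref{prop} and the Cauchy--Schwarz inequality yield $\E(|v_T(o)|-k)_+^2\le T^{-2}$ for large $T$. Taking $\delta$ small enough, we conclude that for large $T$,
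\begin{equation}\label{vsmall}
\E|v_T(o)|\le k+T^{-1}\le T^{-\beta}.
\end{equation}

\emph{Step 3: return to $X$.} By \eqref{ibp} and \eqref{vsmall},
\begin{equation}\label{almost}
\Big|\E\big[(F\,\partial_o\tilde H-\partial_oF)(Y_T)\big]\Big|\le T^{-\beta}\sup|F| .
\end{equation}
By Lemma \ref{lem:couple}, both $F(Y_T)-F(X_T)$ and $\partial_oF(Y_T)-\partial_oF(X_T)$ are $\prec1/T$. As $\partial_o\tilde H(Y_T)\prec1$ and $\beta<1/4$, it remains to show that for large $T$,
\begin{equation}\label{force}
\E\big|\partial_o\tilde H(Y_T)-\partial_oH(X_T)\big|\le T^{-1/3}.
\end{equation}

The bonds at $o$ that leave $\ball(o,n/2)$ contribute $\prec T^mn^{-s}$ to either force. Let $e\ni o$ be any other bond, let $\zeta=\nabla_eY_T$, and fix $\epsilon>0$. Applying \eqref{ibp} to functions of $\nabla_e\phi$, and using \eqref{Ybounds} and \eqref{vsmall}, we get $|\E f'(\zeta)|\le CT^\epsilon\sup|f|$ for all bounded $C^1$ functions $f$ with bounded derivative. So $\zeta$ has a density bounded by $CT^\epsilon$.

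Put $\lambda=T^{-1/2}$. Outside an event whose probability decays faster than any power, $|\zeta|\le T^\epsilon$ and $|\zeta-\nabla_eX_T|\le\lambda$. By monotonicity, both $\tilde V_e'(\zeta)$ and $V_e'(\nabla_eX_T)$ then lie between $V_e'(\zeta-\lambda)$ and $V_e'(\zeta+\lambda)$. Moreover,
\[
\int_{-T^\epsilon}^{T^\epsilon}\big(V_e'(r+\lambda)-V_e'(r-\lambda)\big)\,dr\le4\lambda\sup_{|r|\le T^\epsilon+1}|V_e'(r)|\le C\lambda J_eT^{(m+1)\epsilon}.
\]
The exceptional event is negligible, since both forces along $e$ are $\prec J_e$. Thus
\[
\E\big|\tilde V_e'(\zeta)-V_e'(\nabla_eX_T)\big|\le CJ_eT^{(m+2)\epsilon-1/2}.
\]
Summing over $e$ and taking $\epsilon$ small proves \eqref{force}. The last assertion of the theorem follows by taking $s$ close to $1$.
\end{proof}

We now pass from the functional \eqref{defect} to conditional distributions.

\begin{lemma}[Integration by parts implies the Gibbs property]\label{lem:dlr}
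If $\mu$ is tempered and $\cJ_x(\mu,F)=0$ for all $x\in S$ and $F\in\cC$, then $\mu$ is a Gibbs measure.
\end{lemma}

\begin{proof}
Fix a finite set $A\subset S$. In the quotient case, set the height to zero at a site outside $A$. Take $F=f(\phi|_A)\,g(\phi|_{A^c})$, where $g$ is any smooth bounded local function with bounded derivatives, and $f$ ranges over a countable dense subset of $C_c^\infty(\R^A)$. It follows that, almost surely, the conditional law $\nu$ of $\phi|_A$ given $\phi|_{A^c}$ satisfies
\[
\partial_x\nu=-(\partial_xH)\,\nu,\qquad x\in A,
\]
in the sense of distributions. The right side is a locally finite measure, so $\nu$ has a density of locally bounded variation. The same equation then shows that this density lies in $W^{1,1}_{\mathrm{loc}}$. The function $H_A$ is locally Lipschitz, with partial derivatives $\partial_xH$ almost everywhere. Hence $D(e^{H_A}\nu)=0$, and $\nu$ is proportional to $e^{-H_A}$.
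\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
A solution with $\mu_t=\mu$ for all $t$ is tempered. Letting $t\to\infty$ in Theorem \ref{thm:rate} gives $\cJ_x(\mu,F)=0$ for all $x$ and $F$. Now apply Lemma \ref{lem:dlr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Tightness follows from the moment bounds and the connectedness of the graph. Suppose that $\mu_{t_i}\to\mu$ weakly, with $t_i\to\infty$. Then $\mu$ is tempered by Fatou's lemma. Theorem \ref{thm:rate} gives
\[
\Big|\int\partial_xF\,d\mu\Big|\le\sup|F|\cdot\sup_t\E|\partial_xH(X_t)|,\qquad F\in\cC .
\]
So each $\nabla_e\phi$ has a density under $\mu$, and each function $V_e'(\nabla_e\phi)$ is continuous $\mu$-almost everywhere. By temperedness, each of these functions is uniformly integrable under $(\mu_t)$, and the series defining $\partial_xH$ converges in $L^1(\mu_t)$ uniformly in $t$. Hence $\cJ_x(\mu,F)=\lim_i\cJ_x(\mu_{t_i},F)=0$, and $\mu$ is Gibbs by Lemma \ref{lem:dlr}.

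If $t\mapsto\mu_t$ is periodic, Theorem \ref{thm:rate} shows that $\cJ_x(\mu_t,\cdot)=0$ for all $x$ and $t$. For smooth $F\in\cC$ with bounded third derivatives, It\^o's formula then gives
\[
\int F\,d\mu_t-\int F\,d\mu_0=-\int_0^t\sum_x\cJ_x(\mu_r,\partial_xF)\,dr=0 .
\]
These functions determine the law, so $\mu_t=\mu_0$ for all $t$.
\end{proof}

\end{document}
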